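# The $p$-commensurator of a free group is finitely presented

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ be a non-abelian free group of finite rank and $p$ a prime. We prove that the group $\operatorname{Comm}_p(F)$ of commensurations of $F$ preserving the pro-$p$ topology is finitely presented. This gives finitely presented simple subgroups of $\operatorname{Comm}(F)$ that contain every $\operatorname{Aut}(F_n)$ and Hall's universal group. It also shows that every non-abelian free pro-$p$ group of finite rank is an open subgroup of a compactly generated simple locally compact group. This answers a problem in the Caprace–Monod list and the Kourovka Notebook.

## 1. Introduction

Let $F$ be free of finite rank $d\ge2$. Its abstract commensurator $\operatorname{Comm}(F)$ is the group of isomorphisms between finite-index subgroups, modulo agreement on a finite-index subgroup. Bering and Studenmund [BS] proved that it contains Hall's universal group, and hence every countable locally finite group. They noted how little was known about its structure.

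Its normal subgroups are now understood. There is a smallest non-trivial normal subgroup, which is simple [Ca] and of infinite index [B+]. The quotient is free abelian of infinite rank [LB]. Neither $\operatorname{Comm}(F)$ [BB] nor this simple subgroup [Ca] is finitely generated.

Fix a prime $p$. A subgroup of $F$ is *$p$-open* if it contains a normal subgroup of $p$-power index. The isomorphisms between $p$-open subgroups define the *$p$-commensurator*
$$G=\operatorname{Comm}_p(F)\le \operatorname{Comm}(F).$$
Let $\mathbf F$ be the pro-$p$ completion of $F$. Its commensurator $\operatorname{Comm}(\mathbf F)$ is a totally disconnected locally compact group. It contains $G$, and it contains $\mathbf F$ as an open subgroup.

The best previous results are due to Barnea, Ershov, Le Boudec, Reid, Vannacci and Weigel. We use the following ones in §6.

**Theorem 1.1** ([B+, §1.4 and Theorems C, F]). *The group $G$ is generated by the groups $\operatorname{Aut}(V)$ with $V$ $p$-open. Both $G$ and the open subgroup $\langle\mathbf F,G\rangle$ of $\operatorname{Comm}(\mathbf F)$ have an abstractly simple subgroup of index at most two.*

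The same authors found finitely generated simple subgroups of $G$ containing $F$, for infinitely many $d$. They also constructed compactly generated simple groups with open subgroups that are quotients of $\mathbf F$ approximating $\mathbf F$ [B+, Theorems B, H]. They left open the following question. It arose from [BEW] and is [CM, Problem 20.5.2] and part 2 of [Ko, Problem 19.10].

> Is there a compactly generated, topologically simple group containing $\mathbf F$ as an open subgroup?

To my knowledge, even finite generation of $G$ was unknown. Our main result is the following.

**Theorem A.** *For every prime $p$ and every $d\ge 2$, the group $\operatorname{Comm}_p(F)$ is finitely presented.*

**Theorem B.** *If $p=2$ or $d$ is even, then $\operatorname{Comm}_p(F)$ is a finitely presented simple group. Otherwise it has a finitely presented simple subgroup of index two. In both cases the simple group contains Hall's universal group and $\operatorname{Aut}(F_n)$ for every $n$.*

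**Theorem C.** *For every $p$ and every $d\ge2$, the free pro-$p$ group of rank $d$ is an open subgroup of a compactly generated, abstractly simple, totally disconnected locally compact group.*

For example, the groups $\operatorname{Comm}_p(F_2)$ are finitely presented and simple. They are pairwise non-isomorphic by [B+, Theorem D]. That $\operatorname{Aut}(F_n)$ embeds in some finitely presented simple group was first proved in [BFHZ], using twisted Brin–Thompson groups.

Whether $\operatorname{Comm}(\mathbf F)$ itself is simple is asked in [CM, p. 349] and left open in [B+]. A by-product of our method answers this for most $p$.

**Proposition D.** *If $p\ge5$, or if $p=3$ and $d$ is odd, then $\operatorname{Comm}(\mathbf F)$ has a proper open normal subgroup of finite index.*

**Method.** We show that a consistent lift of the isomorphisms between $p$-open subgroups of index at most $p^N$ extends to index $p^{N+1}$, once $N\ge21$. An automorphism of a subgroup of small index acts on many sheets of a covering graph at once. A commutator of two such automorphisms can act on just the common sheets. This use of commutators as intersections goes back at least to Maurer and Rhodes [MR]. Deriving all relations from boundedly many is in the spirit of the work of Krstić and McCool on Steinberg groups [KM].

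**Conventions.** Maps compose from right to left, and $[g,h]=ghg^{-1}h^{-1}$. We describe an automorphism by listing the basis elements it changes. $F(Z)$ is the free group on $Z$. All free groups have finite rank.

## 2. Automorphisms of free groups

Let $X=B*F(Z)$ be free, with a fixed basis of $B$. Let $\operatorname{Aut}(X;B)$ be the group of automorphisms fixing $B$ pointwise, and let $\operatorname{SAut}(X;B)$ be its subgroup of determinant one. Suppose $a\in Z^{\pm1}$, and $b\ne a^{\pm1}$ is a basis element of $X$ or the inverse of one. Write $\nu_{a,b}$ for the automorphism $a\mapsto ba$. For $a,b\in Z^{\pm1}$ put
$$w_{a,b}=\nu_{b^{-1},a^{-1}}\,\nu_{a^{-1},b}\,\nu_{b,a}.$$
This is the signed transposition $a\mapsto b^{-1}$, $b\mapsto a$.

**Theorem 2.1** (Gersten [Ge] for $B=1$; Sadofschi Costa [SC, §2] in general). *If $|Z|\ge3$, then $\operatorname{SAut}(X;B)$ is generated by the $\nu_{a,b}$, with the following defining relations, taken whenever their terms are defined:*

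1. $\nu_{a,b}\nu_{a,b^{-1}}=1$;
2. $[\nu_{a,b},\nu_{a',b'}]=1$ *if* $a\ne a'$, $b\ne a'^{\pm1}$ *and* $b'\ne a^{\pm1}$;
3. $[\nu_{b,a^{-1}},\nu_{c,b^{-1}}]=\nu_{c,a}$;
4. $w_{a,b}=w_{a^{-1},b^{-1}}$;
5. $w_{a,b}^4=1$.

By (3) this group is perfect. Each relation involves at most four elements of $Z$. The generators occurring in one relation change at most two basis elements in total.

**Lemma 2.2.** *Let $R\to H$ be a central extension and let $H'\le H$ be perfect. There is a unique perfect subgroup of $R$ with image $H'$, called the perfect lift of $H'$. It lies in every subgroup whose image contains $H'$. It is normalized by every element whose image normalizes $H'$.*

*Proof.* A commutator in $R$ depends only on the images of its two entries. So the subgroup generated by the commutators of lifts of elements of $H'$ has all these properties. ∎

The next lemma follows the arguments of Steinberg and Gersten.

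**Lemma 2.3.** *Let $|Z|\ge5$, and let $H=\operatorname{SAut}(X;B)$ act on $\mathbb R^Z=H_1(X;\mathbb R)/H_1(B;\mathbb R)$. The universal central extension of $H$ is the pullback $\widehat H$ of the spin double cover of $\mathrm{SL}(\mathbb R^Z)$.*

*Proof.* Let $q:L\to H$ be the universal central extension, and let tildes denote lifts. For $g\in H$, the map $h\mapsto[\tilde g,\tilde h]$ is a homomorphism from the centralizer of $g$ to the abelian group $\ker q$. It therefore vanishes on the derived subgroup of that centralizer.

Given a relation (2), choose an element of $Z$ not involved in it. Using this element, (3) writes $\nu_{a',b'}$ as a commutator of two elements centralizing $\nu_{a,b}$. Hence (2) holds for arbitrary lifts.

Put $n_{c,a}=[\tilde\nu_{b,a^{-1}},\tilde\nu_{c,b^{-1}}]$. Two choices of $b$ are related by a determinant-one signed permutation of $Z_0=Z\setminus\{a^{\pm1},c^{\pm1}\}$. This permutation lies in the perfect group $\operatorname{SAut}(F(Z_0))$, which centralizes $\nu_{c,a}$. So $n_{c,a}$ is independent of $b$.

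Consequently the $n_{c,a}$ satisfy (3), and $\tilde\sigma n_{c,a}\tilde\sigma^{-1}=n_{\sigma c,\sigma a}$ for every determinant-one signed permutation $\sigma$ of $Z$. Relation (1) follows from (2) and the identity $[g^{-1},h]=g^{-1}[g,h]^{-1}g$.

Define $\tilde w_{a,b}$ using the $n$'s. Conjugating it by its own square gives (4). The element $z=\tilde w_{a,b}^4$ is central, so by conjugation it is independent of $(a,b)$. By (1) we have $\tilde w_{a,b}^{-1}=\tilde w_{a,b^{-1}}$, whence $z^2=1$. The $n$'s generate $L$ by Lemma 2.2, so Theorem 2.1 gives $\ker q=\langle z\rangle$.

Finally, $\widehat H$ does not split, because the lifts of $\operatorname{diag}(-1,-1,1,1,\dots)$ and $\operatorname{diag}(1,-1,-1,1,\dots)$ do not commute. So $\widehat H$ is perfect, and $L=\widehat H$. ∎

We need generators for two kinds of congruence subgroup.

**Lemma 2.4.** *Let $X=A*F(Y)$ be free, with $|Y|\ge3$. Let $\chi$ be a homomorphism from $X$ to a finite abelian group with $\chi(Y)=0$. Put*
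$$D=\{\varphi\in\operatorname{Aut}(X;A):\chi\varphi=\chi\},\qquad E=[D,D].$$
*Call an automorphism elementary if it multiplies one $y\in Y$, on the left or right, by an element of $A\cap\ker\chi$ or by some $az^{\pm1}a^{-1}$ with $a\in A$ and $z\in Y\setminus\{y\}$.*

*Then $E$ is perfect and is generated by the elementary automorphisms. The group $D/E$ is generated by the classes of*
$$\iota_y:y\mapsto y^{-1},\qquad \kappa_{y,a}:y\mapsto aya^{-1}\quad(a\in A).$$
*These classes do not depend on $y$. The second depends only on $\chi(a)$, and does so homomorphically. A transposition of two elements of $Y$ has the class of $\iota_y$.*

*Proof.* The group $\operatorname{Aut}(X;A)$ is generated by the $\iota_y$ and the right multiplications of $y\in Y$ by other basis elements. Let $T\ni1$ be a transversal of $A\cap\ker\chi$ in $A$. For $f:Y\to T$, consider the automorphism sending every $y$ to $yf(y)$. These form a transversal of $D$ in $\operatorname{Aut}(X;A)$. The resulting Schreier generators of $D$ have the forms
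$$y\mapsto yb,\qquad y\mapsto y(aza^{-1})b,\qquad y\mapsto ay^{-1}a^{-1}b,$$
with $a\in A$ and $b\in A\cap\ker\chi$.

Let $E'$ be generated by the elementary automorphisms. Then $D$ is generated by $E'$, the $\iota_y$ and the $\kappa_{y,a}$, and the latter two families normalize $E'$. Using a third element of $Y$ as in (3), every elementary automorphism is a commutator of two others. So $E'$ is perfect.

Since $E'\supseteq\operatorname{SAut}(F(Y))$, the classes of $\iota_y$ and $\kappa_{y,a}$ modulo $E'$ are independent of $y$, and transpositions have the class of $\iota_y$. The generators belonging to different $y$ commute. Hence $D/E'$ is abelian and $E'=E$. Finally, $a\mapsto\kappa_{y,a}E$ is a homomorphism that kills $A\cap\ker\chi$. ∎

**Lemma 2.5.** *Let $X$ be free of rank at least $4$, and let $\chi:X\to\mathbb F_p$ be onto. Fix a basis containing an element $x$ of $\ker\chi$. Then $C=\{\varphi\in\operatorname{Aut}(X):\chi\varphi=\chi\}$ is generated by those of its elements that change only one basis element.*

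*Proof.* Let $C'$ be the subgroup they generate. After rescaling $\chi$, some basis element $t$ has $\chi(t)=1$. Multiply the other basis elements by powers of $t$ to obtain a new basis $\{t\}\cup Y$ with $x\in Y$ and $\chi(Y)=0$.

An automorphism that fixes $t$ and changes one element of $Y$ changes only one element of the old basis. By Lemma 2.4, $C'$ therefore contains the stabilizer $D$ of $t$ in $C$. It also contains some automorphisms sending $t$ to $tx$ and to $xt$, and hence all elements of $C$ that do so. Conjugating by permutations of $Y$, we find that $C'$ contains $t\mapsto ty$ and $t\mapsto yt$, in the new basis, for every $y\in Y$.

By Magnus [Ma], the kernel of the action on $H_1(X)$ is generated by the maps $e\mapsto fef^{-1}$ and $e\mapsto e[f,g]$, for distinct basis elements $e,f,g$. In the new basis all of these lie in $C'$. So we may work in $H_1(X)=\mathbb Zt\oplus\mathbb Z^Y$. There the image of $C'$ contains $\mathrm{GL}(\mathbb Z^Y)$ and the maps $t\mapsto t+y$ and $y\mapsto y+pt$.

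For $\varphi\in C$, the vector $\varphi(t)=\alpha t+\xi$ is primitive and $\alpha\equiv1\pmod p$. These operations take it successively to
$$\alpha t+\beta y_1,\qquad \alpha t+\beta y_1+\alpha y_2,\qquad \alpha t+y_1,\qquad t+y_1,\qquad t.$$
Finally, a matrix that fixes $t$ and preserves $\chi$ is induced by an element of $D$. ∎

## 3. Reduction to an extension problem

The *level* of a $p$-open subgroup $V$ is $\log_p[F:V]$. Two $p$-open subgroups are isomorphic exactly when their levels agree. The $p$-open subgroups of $V$ are precisely the $p$-open subgroups of $F$ contained in $V$.

By uniqueness of roots, $\operatorname{Aut}(V)$ embeds in $G$. If we embed $F$ in $G$ by inner automorphisms, then $\operatorname{Aut}(V)$ is the normalizer of $V$ in $G$.

An *$N$-representation* in a group $\Gamma$ assigns an element $\theta(f)\in\Gamma$ to every isomorphism $f$ between $p$-open subgroups of level at most $N$, so that
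$$\theta(fg)=\theta(f)\theta(g),\qquad \theta(f|_V)=\theta(f).\tag{3.1}$$
The first rule applies when the range of $g$ is the domain of $f$. The second applies when $V$ is a $p$-open subgroup of the domain of $f$, of level at most $N$. Given a homomorphism $q:\Gamma\to G$, we call $\theta$ an *$N$-lift* if $q\theta(f)$ is always the class of $f$.

Suppose $g\in\operatorname{Aut}(V)\cap\operatorname{Aut}(V')$, where both levels are at most $N$. Then $g$ normalizes $\langle V,V'\rangle$, so both readings of $\theta(g)$ agree. We may therefore write $\theta(g)$ without specifying the subgroup.

**Lemma 3.1.** *The group $\Gamma_N$ with generators $\theta(f)$ and relations (3.1) is finitely presented.*

*Proof.* The isomorphisms at one level form a connected groupoid with finitely many objects. Its vertex groups are automorphism groups of free groups, which are finitely presented by Nielsen's theorem. So the first rule defines a finitely presented group.

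Now consider the groupoid of pairs $V\le U$ of levels at most $N$, with isomorphisms of pairs as morphisms. It has finitely many objects, and its vertex groups have finite index in the groups $\operatorname{Aut}(U)$. So it is finitely generated. Both sides of the second rule are multiplicative on this groupoid. It therefore suffices to impose that rule on finitely many generators. ∎

**Lemma 3.2.** *Let $\theta$ be an $N$-representation. Let $V<M_1<M_2$ have levels $N+1$, $N$, $N-1$, with $V\lhd M_2$ and $M_2/V\cong\mathbb F_p^2$. (Omit $M_2$ if $N=0$.) Suppose a homomorphism $s:\operatorname{Aut}(V)\to\Gamma$ agrees with $\theta$ on each $\operatorname{Aut}(M_j)\cap\operatorname{Aut}(V)$. Then $\theta$ extends to an $(N+1)$-representation equal to $s$ on $\operatorname{Aut}(V)$. If $\theta$ is a lift and $qs$ is the inclusion, the extension is a lift.*

*Proof.* The group $\operatorname{Aut}(F_r)$ is transitive on flags of each given type in $H_1(F_r;\mathbb F_p)$. This provides the isomorphisms chosen below.

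Given an isomorphism $f:V\to V'$ onto a $p$-open subgroup, choose $M'>V'$ of level $N$ and an isomorphism $g:M_1\to M'$ with $g(V)=V'$. Set
$$\tau(f)=\theta(g)\,s(g^{-1}f).$$
For fixed $M'$ this is independent of $g$, by the hypothesis on $M_1$.

The choices of $M'$ correspond to the subgroups of order $p$ in the finite $p$-group $N_F(V')/V'$. They all commute with a fixed central subgroup of order $p$. So it suffices to compare two choices $M',M''$ generating a group $U'$ with $U'/V'\cong\mathbb F_p^2$. Choose isomorphisms $h',h'':M_2\to U'$ taking $V$ to $V'$, and taking $M_1$ to $M'$ and $M''$ respectively. The hypothesis on $M_2$, applied to $h'^{-1}h''$, gives
$$\theta(h'')s(h''^{-1}f)=\theta(h')s(h'^{-1}f).$$
Thus $\tau$ is well defined. Clearly $\tau(f\alpha)=\tau(f)s(\alpha)$ for $\alpha\in\operatorname{Aut}(V)$.

For $e:V'\to V''$ at level $N+1$, define $\theta(e)=\tau(ef)\tau(f)^{-1}$. This is independent of $f:V\to V'$ and is multiplicative. If $e$ is the restriction of an isomorphism $\tilde e$ of lower level, choose $M'$ inside the domain of $\tilde e$. Then $\tau(ef)=\theta(\tilde e)\tau(f)$, so $\theta(e)=\theta(\tilde e)$. The last assertion follows from the formulas. ∎

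Sections 4 and 5 prove the following.

**Theorem 3.3.** *If $N\ge21$, every $N$-lift extends to an $(N+1)$-lift.*

*Proof of Theorem A from Theorem 3.3.* Let $q:\Gamma_{21}\to G$ be the natural map. Extend the tautological $21$-lift successively to all levels. By (3.1), the result defines a homomorphism $\theta:G\to\Gamma_{21}$ with $q\theta=\mathrm{id}$. So $q$ is onto, and its kernel is normally generated by the elements $\gamma^{-1}\theta(q\gamma)$, for $\gamma$ in a finite generating set. Lemma 3.1 completes the proof. ∎

## 4. Lifting relative automorphism groups

In §§4–5, fix an $N$-lift $\theta$ with respect to $q:\Gamma\to G$, and a $p$-open subgroup $U$ of level $N-15$.

### 4.1 Frames

A *frame* consists of:

- a decomposition $U=A*F(S)$ with $|S|\ge3$;
- a finite set $\Lambda$ with $|\Lambda|\ge16$;
- a homomorphism $\pi:U\to P=\mathbb F_p^\Lambda$ with $\pi(A)=P$ and $\pi(S)=0$.

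We call the elements of $S$ *letters*, and write $e_i$ for the standard basis vectors of $P$. For $I\subseteq\Lambda$ put
$$W_I=\{u\in P:u_i=0\text{ for all }i\in I\},\qquad V_I=\pi^{-1}(W_I),$$
$$D_I=\{\varphi\in\operatorname{Aut}(V_I;A\cap V_I):\pi\varphi=\pi\},\qquad E_I=[D_I,D_I].$$
If $I\subseteq J$, then $D_I\le D_J$ and $E_I\le E_J$. If $|I|\le15$, then $V_I$ has level at most $N$, so $\theta$ is a homomorphism on $D_I$. Write $V=V_\Lambda$ and $B=A\cap V$.

Choose $t_u\in A$ with $\pi(t_u)=u$ and $t_0=1$. For $x\in S$ put $x_u=t_uxt_u^{-1}$. If $T\ni0$ is a transversal of $W_I$ in $P$, the covering graph corresponding to $V_I$ gives
$$V_I=(A\cap V_I)*F(x_u:x\in S,\ u\in T).\tag{4.1}$$

By Lemma 2.4, $E_I$ is perfect, and $D_I/E_I$ is generated by a class $\iota_I$ and classes $\kappa_I(w)$ for $w\in W_I$. Other choices change the basis (4.1) by an element of $D_I$, so they give the same classes. We have $V=B*F(Z)$ with $Z=\{x_u:x\in S,\ u\in P\}$, and $E_\Lambda=\operatorname{SAut}(V;B)$.

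**Lemma 4.1.** *Let $i\notin I$ and $J=I\cup\{i\}$. The map $D_I/E_I\to D_J/E_J$ sends $\iota_I$ to $\iota_J^p$, and kills $\kappa_I(w)$ for $w\in W_J$. If $p=2$, it sends $\kappa_I(e_i)$ to $\iota_J$.*

*Proof.* Take $a\in A$ with $\pi(a)=e_i$. Each $y=x_u$ in (4.1) gives $p$ basis elements $a^jya^{-j}$ of $V_J$, for $0\le j<p$. The automorphism $\iota_y$ inverts all of them. For $c\in A\cap V_J$, the automorphism $\kappa_{y,c}$ conjugates $a^jya^{-j}$ by $a^jca^{-j}$. Its class is therefore $\kappa_J(\pi c)^p=1$. If $p=2$, then $\kappa_{y,a}$ acts by $y\mapsto aya^{-1}\mapsto a^2ya^{-2}$, with $a^2\in B$. So it has the class of a transposition. ∎

In particular:

**(†)** If $p$ is odd, every $\iota_I$ is represented by the same element $\iota_x\in D_\emptyset$. If $p=2$ and $i\ne j$, then $\iota_{\Lambda\setminus i}$ is represented by an element that also lies in $E_{\Lambda\setminus j}$, namely a representative of $\kappa_{\Lambda\setminus\{i,j\}}(e_j)$.

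Conjugation by $A$ normalizes $D_\Lambda$, and $B$ centralizes it. So $P=A/B$ acts on $D_\Lambda$; write the action as $u\cdot\varphi$. The fixed group of $W_I$ is $D_I$. Indeed, a fixed element $\varphi$ extends to $V_I$ by $vt\mapsto\varphi(v)t$ for $v\in V$ and $t\in A\cap V_I$.

For $Y\subseteq Z$ with $|Y|\ge3$, let
$$H(Y)=\operatorname{SAut}(B*F(Y);B),$$
extended by the identity on $Z\setminus Y$. Let $P$ act on $Z$ by translating subscripts. Since $t_ux_vt_u^{-1}$ is a $B$-conjugate of $x_{u+v}$, we have $u\cdot H(Y)=H(Y+u)$.

Call $I$ *admissible* for $Y$ if the sets $Y+u$, for $u\in W_I$, are pairwise disjoint. The groups $H(Y+u)$ then generate their direct product. For $h\in H(Y)$ and $\Omega\subseteq W_I$, put $h_\Omega=\prod_{u\in\Omega}u\cdot h$. Then
$$[h_\Omega,h'_{\Omega'}]=[h,h']_{\Omega\cap\Omega'}.\tag{4.2}$$
If $\Omega$ is a coset of $W_J$ with $J\supseteq I$, then $h_\Omega\in D_J$. Since $H(Y)$ is perfect, in fact $h_\Omega\in E_J$.

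Call $Y=\{x_u,y_v,z_w\}$ a *standard triple* if the letters $x,y,z$ are distinct. The empty set is admissible for a standard triple.

**Lemma 4.2.** *The group $E_J$ is generated by the elements $h_{W_J}$, where $h\in H(Y)$ and $Y$ is a standard triple. It is also generated by the groups $E_I$ with $I\subseteq J$ and $|I|\le1$.*

*Proof.* Consider the elementary generators of $E_J$ from Lemma 2.4. One that multiplies $x_u$ by a conjugate of $x_v^{\pm1}$, with the same letter $x$, is a commutator of two that each involve two different letters.

Every other generator multiplies some $x_u$ by an element of $B$, or by
$$ay_v^{\pm1}a^{-1}=by_{v'}^{\pm1}b^{-1},\qquad y\ne x,\ b\in B.$$
The same formula defines an element $h\in H(Y)$ for a standard triple $Y$. The generator equals $h_{W_J}$, since both lie in $D_J$ and agree on the basis (4.1).

The second assertion now follows from (4.2), because $H(Y)$ is perfect and $W_J=\bigcap_{j\in J}W_{\{j\}}$. ∎

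### 4.2 The lift

For $J\subseteq\Lambda$ define
$$L_J=\langle\theta(E_I):I\subseteq J,\ |I|\le1\rangle\le\Gamma,\qquad L=L_\Lambda.$$
The group $L_J$ is perfect. By Lemma 4.2 it maps onto $E_J$, and it equals $\theta(E_J)$ when $|J|\le15$.

**Proposition 4.3.** *The map $q:L\to\operatorname{SAut}(V;B)$ is a central extension. If $|\Lambda|=16$, it is an isomorphism.*

*Proof.* **Step 1: direct powers.** Let $I$ be admissible for $Y$, with $|I|\le12$. Let $R=R(Y,I)\le L$ be generated by all $\theta(h_\Omega)$, where $h\in H(Y)$ and $\Omega\subseteq W_I$ is a coset of some $W_J$ with $J\supseteq I$ and $|J|\le15$. This group is perfect.

For $i\notin I$ and $c\in\mathbb F_p$, let $\Omega_{i,c}=\{u\in W_I:u_i=c\}$. By (4.2), $R$ is generated by the elements $\theta(h_{\Omega_{i,c}})$, and
$$q(R)=\prod_{u\in W_I}H(Y+u).$$
We claim that $R\to q(R)$ is a central extension.

Let $R_{i,c}$ be generated by the elements $\theta(h_{\Omega_{i,c}\cap\Omega_{j,e}})$, for all $h,j,e$. If $c\ne c'$, then $R_{i,c}$ commutes with $R_{i,c'}$. Indeed, any two of their generators come from commuting elements of a single group $E_{I\cup\{i,j,j'\}}$, on which $\theta$ is a homomorphism. For fixed $i$ the groups $R_{i,c}$ generate $R$, so they are normal in $R$.

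Suppose a perfect group is a product of normal subgroups $X_\alpha$, and also a product of normal subgroups $X'_\beta$. It is then the product of the groups $[X_\alpha,X'_\beta]\le X_\alpha\cap X'_\beta$. Applying this repeatedly shows that $R$ is the product of the normal subgroups
$$R_u=\bigcap_{i\notin I}R_{i,u_i}\qquad(u\in W_I).$$

If $c\ne u_i$, then $\theta(h_{\Omega_{i,c}})$ centralizes $R_u$. Since $\theta(h_{W_I})=\prod_c\theta(h_{\Omega_{i,c}})$, the element $\theta(h_{\Omega_{i,u_i}})$ acts on $R_u$ by conjugation exactly as $\theta(h_{W_I})$ does. Thus every generator $g$ of $R$, and hence every $g\in R$, acts on $R_u$ as $\theta(h_{W_I})$ does, where $u\cdot h$ is the $u$-coordinate of $q(g)$. In particular $R\cap\ker q$ centralizes every $R_u$. This proves the claim.

**Step 2: gluing.** Let $3\le|Y|\le7$. Any seven points of $P$ are distinguished by at most six coordinates. So $Y$ has an admissible set $I$ with $|I|\le6$. Let $L(Y)$ be the perfect lift of $H(Y)$ in $R(Y,I)$.

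If $I'$ is another such set, then $R(Y,I\cup I')\le R(Y,I)\cap R(Y,I')$. By Lemma 2.2, $L(Y)$ is independent of $I$. If $Y\subseteq Y'$, choosing $I$ admissible for $Y'$ shows that $L(Y)\le L(Y')$.

For a standard triple $Y$ we have $R(Y,\emptyset)=R(Y+u,\emptyset)$ for all $u\in P$. By Lemma 2.2 this group is generated by the groups $L(Y+u)$. Lemma 4.2 now shows that $L$ is generated by the groups $L(Y)$ with $|Y|=3$.

Let $K$ be generated by the groups $L(Y)\cap\ker q$ with $|Y|\le4$. Such a $Y$ and any triple together have at most seven elements. So $K$ is central in $L$.

In $L/K$ we have sections of $q$ over the groups $H(Y)$ with $|Y|\in\{3,4\}$, compatible with inclusions. They give each $\nu_{a,b}$ a well-defined lift. Indeed, any two triples containing the elements of $Z$ involved in $\nu_{a,b}$ are connected by a sequence of such triples, changing one element at a time. Every relation of Theorem 2.1 holds for these lifts, since it involves at most four elements of $Z$. We obtain a surjective section $\operatorname{SAut}(V;B)\to L/K$. Hence $L\cap\ker q=K$ is central.

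**Step 3: the kernel.** Let $|\Lambda|=16$ and $J=\Lambda\setminus i$. Choose $a\in A$ with $\pi(a)=e_i$. For a letter $x=x_0$, define $\rho_x\in D_J$ to be $\iota_x$ if $p$ is odd and $\kappa_{x,a}$ if $p=2$, using the basis (4.1) of $V_J$. For distinct letters $x,y,z$, the elements
$$\alpha=\rho_x\rho_y^{-1},\qquad\beta=\rho_y\rho_z^{-1}$$
lie in $E_J$ and commute. Since $|J|=15$, they have commuting lifts $\theta(\alpha),\theta(\beta)\in L$.

On $\mathbb R^Z$, the maps $\rho_x,\rho_y,\rho_z$ are orthogonal involutions. Their $(-1)$-eigenspaces are mutually orthogonal and have odd dimension, namely $p$ if $p$ is odd and $1$ if $p=2$. The spin lifts of $\alpha$ and $\beta$ are therefore even products of vectors from one orthonormal family, with an odd number of common factors. So they anticommute. Thus $L$ is not the extension $\widehat H$ of Lemma 2.3, and $q$ is injective on $L$. ∎

### 4.3 The remaining elements of $D_{\Lambda\setminus i}$

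To handle the classes $\kappa$, we introduce a seventeenth coordinate.

**Proposition 4.4.** *If $|\Lambda|=16$ and $|S|\ge4$, then $\theta(D_{\Lambda\setminus i})$ normalizes $L$ for every $i\in\Lambda$.*

*Proof.* Write $\Lambda=\{1,\dots,16\}$, $i=1$ and $J=\{2,\dots,16\}$. Since $\theta(E_J)\le L$, it suffices to treat one representative of $\iota_J$ and one of $\kappa_J(e_1)$.

For $\iota_J$ use (†). The group $\theta(D_\emptyset)$ normalizes each $\theta(E_I)$ with $|I|\le1$, so it normalizes $L$. The group $\theta(E_{\Lambda\setminus2})$ lies in $L$.

Now let $\kappa=\kappa_{x,a}\in D_J$, where $x\in S$, $a\in A$ and $\pi(a)=e_1$. Choose a letter $y\ne x$. Define $\pi_0:U\to\mathbb F_p$ by $\pi_0(y)=1$ and $\pi_0(A)=\pi_0(S\setminus y)=0$. We use two more frames, both with the decomposition $U=(A*\langle y\rangle)*F(S\setminus y)$:

- the frame marked $\flat$ has coordinates $\pi_0,\pi_1,\dots,\pi_{16}$;
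- the frame marked with a prime has coordinates $\pi_j$ for $j\in J'=J\cup\{0\}$.

By the definitions, $E_I^\flat\le E_I$ for $I\subseteq\Lambda$, and $E_I^\flat\le E_I'$ for $I\subseteq J'$. Hence
$$L^\flat_\Lambda\le L,\qquad L^\flat_{J'}\le L'.$$

The automorphism $\kappa$ lies in both $D'_J$ and $D^\flat_J$, and has the form $\kappa_{x,a}$ in each. Since $\pi'(a)=0$, it lies in $E'_J$. So $\theta(\kappa)\in L'$.

By Lemma 4.1 for the frame $\flat$, we also have $\kappa\in E^\flat_{J'}$. So some element of $L^\flat_{J'}\le L'$ maps to $\kappa$. By Proposition 4.3, $q$ is injective on $L'$, so that element is $\theta(\kappa)$. Therefore
$$\theta(\kappa)\in L^\flat.$$

Now $L^\flat$ is a central extension of its image, and $\kappa\in D^\flat_\Lambda$ normalizes $E^\flat_\Lambda$. By Lemma 2.2, $\theta(\kappa)$ normalizes the perfect lift $L^\flat_\Lambda$. It also normalizes $\theta(E_J)$.

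It remains to show that these two groups generate $L$. Since $q$ is injective on $L$, we check this on their images. The group $E^\flat_\Lambda$ contains every generator of $\operatorname{SAut}(V;B)$ from Theorem 2.1 that does not involve the letter $y$. Every generator is conjugate to one of these by an even permutation of $S$, and these permutations lie in $E_\emptyset\le E_J$. ∎

## 5. Proof of Theorem 3.3

Since $N\ge21$, the rank of $U$ is at least $1+2^6=65$. Put $\Lambda=\{1,\dots,16\}$. Write a basis of $U$ as
$$\{a_{\ell,i}:\ell\in\{1,2,3\},\ i\in\Lambda\}\sqcup S_0,$$
so that $|S_0|\ge17$. Define $\pi(a_{\ell,i})=e_i$ and $\pi(S_0)=0$. Let $A_\ell=\langle a_{\ell,i}:i\in\Lambda\rangle$.

The free product of any non-empty collection of the $A_\ell$ is the factor $A$ of a frame with this $\pi$. To see this, multiply the remaining basis elements by elements of that factor so that they lie in $\ker\pi$. We use the superscript $\ell$ for the frame with factor $A_\ell$, the superscript $12$ for $A_1*A_2$, and the superscript $*$ for $A_1*A_2*A_3$. The groups $V_I$ and $V$ are common to all these frames. Put $B_\ell=A_\ell\cap V$.

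The covering graph corresponding to $V_I$ contains three connected spanning subgraphs with disjoint edge sets, one for each $A_\ell$. So $V_I$ has a basis containing $S_0$ together with disjoint bases of the three groups $A_\ell\cap V_I$.

Proposition 4.3 gives isomorphisms $s_\ell:\operatorname{SAut}(V;B_\ell)\to L^\ell$ inverse to $q$. Each $s_\ell$ agrees with $\theta$ on $E^\ell_I$ for $|I|\le15$.

### Step 1. The maps $s_\ell$ agree on their overlaps.

By symmetry, it suffices to consider the subgroup $R\le\operatorname{SAut}(V;B_1*B_2)$ on which $s_1=s_2$. It contains $E_I^1\cap E_I^2\supseteq E_I^{12}$ for $|I|\le1$. By Lemma 4.2 it contains $\operatorname{SAut}(V;B_{12})$, where $B_{12}=V\cap(A_1*A_2)$.

Choose $t_u\in A_1$ and $t'_u\in A_2$ with image $u\in P$, and with $t_0=t_0'=1$. Put $y_u=t'_ut_u^{-1}$, and let $S$ be the set of letters of the frame $12$. Then
$$B_{12}=B_1*B_2*F(y_u:u\ne0),\qquad V=B_{12}*F(x_u:x\in S,\ u\in P).$$
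We must show that $R$ contains the generators from Theorem 2.1 that change some $y_u$.

Fix $u\ne0$ and choose $i$ with $c=u_i\in\{1,\dots,p-1\}$. Write $a=a_{1,i}$ and $a'=a_{2,i}$. The group $V_{\{i\}}$ is the free product of $A_1\cap V_{\{i\}}$, $A_2\cap V_{\{i\}}$, and the free group on
$$a'^ja^{-j}\quad(0<j<p),\qquad a^jxa^{-j}\quad(x\in S,\ 0\le j<p).$$

Fix distinct letters $x,z$. Let $\varphi$ multiply $a'^ca^{-c}$ on the right by $a^cxa^{-c}$. Using the auxiliary basis element $a^cza^{-c}$, relation (3) writes $\varphi$ as a commutator in $D^1_{\{i\}}\cap D^2_{\{i\}}$. So $\varphi\in R$.

On $V$, the automorphism $\varphi$ sends $y_v$ to $y_vx_v$ for all $v$ with $v_i=c$, and fixes the other basis elements. Let $\psi\in R$ be $x_u\mapsto z_ux_u$. Then $[\psi,\varphi]\in R$ is the single move $y_u\mapsto y_uz_u$.

All three factors of $w_{y_u,z_u^{-1}}$ now lie in $R$. Conjugating the generators that change $z_u$ by this signed transposition gives all the generators that change $y_u$. So $R=\operatorname{SAut}(V;B_1*B_2)$.

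### Step 2. A lift of $\operatorname{SAut}(V)$.

Apply Theorem 2.1 to $\operatorname{SAut}(V)$, using a basis that contains bases of $B_1,B_2,B_3$. The generators in any one relation change at most two basis elements. So they all lie in a single $\operatorname{SAut}(V;B_\ell)$. By Step 1, the $s_\ell$ therefore extend to a section of $q$ over $\operatorname{SAut}(V)$. Its image is
$$\mathcal L=\langle L^1,L^2,L^3\rangle.$$

### Step 3. A lift of $\operatorname{Aut}(V)$.

For $i\in\Lambda$ let
$$C_i=\{\varphi\in\operatorname{Aut}(V_{\Lambda\setminus i}):\pi\varphi=\pi\},$$
and put $\Delta=\langle\theta(C_i):i\in\Lambda\rangle$. Then $\mathcal L\le\Delta$. We claim that $q:\Delta\to\operatorname{Aut}(V)$ is an isomorphism.

Put $J=\Lambda\setminus i$. By Lemma 2.5, $C_i$ is generated by $D^1_J$, $D^2_J$ and $D^3_J$. The generating classes of $D^\ell_J/E^\ell_J$ have representatives changing only some $x\in S_0$, and these lie in $D^*_J$. So $C_i$ is generated by $D^*_J$ and the three groups $E^\ell_J$.

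Each $\theta(E^\ell_J)$ lies in $\mathcal L$. Since $D^*_J\le D^\ell_J$, Proposition 4.4 shows that $\theta(D^*_J)$ normalizes every $L^\ell$. Hence $\mathcal L$ is normal in $\Delta$.

Moreover, the image of $\theta(C_i)$ in $Q=\Delta/\mathcal L$ is a quotient of $D^*_J/E^*_J$. It is therefore abelian, and generated by the images $\bar\iota_i$ and $\bar\kappa_i$ of $\iota_J$ and $\kappa_J(e_i)$. These satisfy $\bar\iota_i^{\,2}=\bar\kappa_i^{\,p}=1$.

Signed permutations of $\Lambda$ act on $U$ by permuting and inverting the $a_{\ell,i}$, simultaneously for all $\ell$, and fixing $S_0$. Those supported on three given indices lie in $C_n$ for any fourth index $n$. So $\theta$ maps their commutators into $\mathcal L$. In particular $\theta(\sigma)\in\mathcal L$ when $\sigma$ is a $3$-cycle or changes two signs.

If $\sigma$ sends $e_i$ to $\pm e_j$, it conjugates a representative $\kappa\in D^*_J$ of $\kappa_J(e_i)$ to a representative of $\kappa_{\Lambda\setminus j}(\pm e_j)$. By (3.1), $\theta(\sigma\kappa\sigma^{-1})=\theta(\sigma)\theta(\kappa)\theta(\sigma)^{-1}$. It follows that
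$$\bar\kappa_i=\bar\kappa_j=\bar\kappa_i^{-1}\qquad\text{for all }i,j.$$

If $p$ is odd, every $\bar\kappa_i$ is trivial, and the $\bar\iota_i$ coincide by (†). If $p=2$, every $\bar\iota_i$ is trivial by (†), and the $\bar\kappa_i$ coincide. In both cases $|Q|\le2$.

On the other hand, the element $\rho_x\in C_i$ from the proof of Proposition 4.3 has determinant $-1$ on $V$. Thus $q$ induces isomorphisms
$$\mathcal L\to\operatorname{SAut}(V),\qquad Q\to\operatorname{Aut}(V)/\operatorname{SAut}(V).$$
This proves the claim. Let $s:\operatorname{Aut}(V)\to\Delta$ be the inverse of $q$.

### Step 4. Compatibility.

Take $M_1=V_{\Lambda\setminus1}$ and $M_2=V_{\Lambda\setminus\{1,2\}}$. Let $\varphi\in\operatorname{Aut}(M_j)\cap\operatorname{Aut}(V)$. Extend its action on $M_j/V\le P$ to a map $g\in\mathrm{GL}(P)$ fixing the remaining standard basis vectors.

Since the rank $r$ of $U$ exceeds $16$, the group $\mathrm{SL}_r(\mathbb F_p)$ is transitive on surjections $\mathbb F_p^r\to P$. So some $\sigma\in\operatorname{Aut}(U)$ satisfies $\pi\sigma=g\pi$. Then $\sigma$ preserves $M_j$ and lies in $C_3$, while $\sigma^{-1}\varphi\in C_1$. Hence
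$$\theta(\varphi)=\theta(\sigma)\,\theta(\sigma^{-1}\varphi)\in\Delta.$$
Since $q$ is injective on $\Delta$, we get $\theta(\varphi)=s(\varphi)$.

Lemma 3.2 now extends $\theta$ to an $(N+1)$-lift. This proves Theorem 3.3, and with it Theorem A. ∎

## 6. Consequences

### 6.1 Proof of Theorem C

By Theorem A, the open subgroup $\langle\mathbf F,G\rangle$ of $\operatorname{Comm}(\mathbf F)$ is compactly generated. Let $T$ be its abstractly simple subgroup of index at most two, given by Theorem 1.1.

The group $T$ contains the derived subgroup of $\operatorname{Aut}(F)$. That subgroup contains $F$, because conjugation by $y$ is the commutator of $x\mapsto yx$ with conjugation by $x$. By Serre's theorem, finite-index subgroups of finitely generated pro-$p$ groups are open. So $T\cap\mathbf F$ is closed, and $T\supseteq\mathbf F$. Thus $T$ is an open subgroup of finite index in a compactly generated group, and is itself compactly generated. ∎

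### 6.2 Determinants

For $\varphi\in\operatorname{Aut}(U)$, let $\det_U\varphi\in\mathbb F_p^\times$ be its determinant on $H_1(U;\mathbb F_p)$.

**Lemma 6.1.** *Let $U$ be free, or free pro-$p$, of rank $r$. Let $V\lhd U$ be such that $P=U/V$ is a finite $p$-group. If $\varphi\in\operatorname{Aut}(U)$ preserves $V$ and permutes $P$ with sign $\varepsilon$, then*
$$\det\nolimits_V\varphi=\varepsilon^{r-1}\det\nolimits_U\varphi .$$

*Proof.* Let $I_U$ be the augmentation ideal of the (completed) group algebra of $U$ over $\mathbb F_p$. There is a $\varphi$-equivariant exact sequence
$$0\to H_1(V;\mathbb F_p)\to H_0(V;I_U)\to\mathbb F_p[P]\to\mathbb F_p\to0.$$
The term $H_0(V;I_U)$ is a free $\mathbb F_p[P]$-module of rank $r$, with coinvariants $H_1(U;\mathbb F_p)$. Filter it by the powers of the nilpotent augmentation ideal of $\mathbb F_p[P]$. The associated graded space is $\operatorname{gr}\mathbb F_p[P]\otimes H_1(U;\mathbb F_p)$.

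The determinant of $\varphi$ on $\mathbb F_p[P]$ is $\varepsilon$. Its determinant on $H_0(V;I_U)$ is therefore $\varepsilon^r(\det_U\varphi)^{|P|}=\varepsilon^r\det_U\varphi$. The formula follows from exactness. ∎

*Proof of Proposition D.* Lemma 3.2 and its proof apply unchanged to open subgroups of $\mathbf F$. Start with the determinant at level $0$, and use Lemmas 3.2 and 6.1 at each level. This gives a homomorphism
$$\operatorname{Comm}(\mathbf F)\to\mathbb F_p^\times/\langle(-1)^{d-1}\rangle$$
that is induced by the determinant on the automorphism group of each open subgroup. It is onto, and its kernel contains the open subgroup $\mathbf F$. The target is non-trivial in the stated cases. ∎

### 6.3 Proof of Theorem B

**The index.** Suppose $p$ and $d$ are odd. The construction just given, applied to $F$, yields a surjection $G\to\{\pm1\}$. Its kernel must be the simple subgroup of Theorem 1.1.

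Otherwise we show that every homomorphism $\delta:G\to\{\pm1\}$ is trivial. Let $V$ have level at least $2$, and choose a $p$-open $U>V$ with $[U:V]=p$. The rank of $U$ is at least $3$, so $\delta$ kills the perfect groups $\operatorname{SAut}(U)$ and $\operatorname{SAut}(V)$.

Some $\varphi\in\operatorname{SAut}(U)$ preserves $V$ and has determinant $-1$ on $V$:

- If $p=2$, choose a basis of $U$ with exactly one element $a\notin V$. Conjugate another basis element by $a$.
- If $p$ is odd and $d$ is even, then $U$ has even rank. Choose $\varphi$ acting on $U/V$ by a generator of $\mathbb F_p^\times$, and apply Lemma 6.1.

So $\delta$ kills $\operatorname{Aut}(V)$. These groups generate $G$, by Theorem 1.1 applied to a subgroup of level $2$. Hence $\delta$ is trivial, and $G$ is simple by Theorem 1.1.

In both cases the simple subgroup is finitely presented by Theorem A, and it contains every perfect subgroup of $G$. In particular it contains $\operatorname{SAut}(F_r)$ for arbitrarily large $r$, and hence every $\operatorname{Aut}(F_n)$.

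**Hall's group.** Hall's universal group is perfect and is the union of a chain of finite groups $1=K_0\le K_1\le\cdots$. It suffices to embed these groups compatibly in $G$. As in [BS] we use actions permuting free bases, but here all subgroups must be $p$-open.

For a finite group $K$ and $r\ge1$, put $P_K=\mathbb F_p[K]$ and consider the faithful $K$-set
$$X(K,r)=\{*\}\sqcup\bigl(\{1,\dots,d-1\}\times P_K^{\,r}\bigr).$$
Suppose $K$ acts on a $p$-open subgroup $V$ by permuting a basis $X\cong X(K,r)$. This holds for $K=1$ and $r=1$, with $V$ of level $1$.

The set $X$ contains a copy $\{t_u\}$ of the $K$-set $P_K\setminus0$. Define an equivariant surjection $\chi:V\to P_K$ by sending $t_u$ to $u$ and the other basis elements to $0$. Together with $t_0=1$, the $t_u$ form a $K$-invariant Schreier transversal.

So $K$ permutes the Schreier basis $t_uxt_{u+\chi(x)}^{-1}$ of $\ker\chi$. This basis is indexed by $P_K\times X$ with the pairs $(0,t_u)$, $u\ne0$, removed. By cancellation of finite $K$-sets, it is isomorphic to $X(K,r+1)$. Thus we can increase $r$ by one without changing the embedding $K\to G$.

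Given a finite group $K'\ge K$, increase $r$ until $r=[K':K]\,r'$ for an integer $r'$. Then $X(K,r)$ is the restriction of $X(K',r')$ to $K$. So the embedding of $K$ extends to an embedding of $K'$ of the same form. Induction along the chain completes the proof. ∎
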